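\documentclass[11pt,a4paper]{article}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\opdiv}{\operatorname{div}}
\newcommand{\oprot}{\operatorname{rot}}
\newcommand{\ep}{\epsilon}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\jb}[1]{\langle #1\rangle}

\begin{document}

\title{Stability of planar flows past an obstacle with suction\\ at large Reynolds numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract.}
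An irrotational flow outside a planar obstacle solves the Navier-Stokes system for every viscosity. We prove that every such flow which tends to a nonzero velocity at infinity and has suction along the whole wall is nonlinearly asymptotically stable at all large Reynolds numbers, under the Dirichlet boundary condition. The obstacle is any smooth Jordan domain, the flow need not be small, and the admissible size of the disturbances does not depend on the viscosity. The circulation around the obstacle relaxes on a time scale exponential in the Reynolds number, and we show that this scale cannot be shortened. We also treat flows at rest at infinity, including the scale-critical flows with large suction.

\tableofcontents

\section{Introduction}

Let $\Omega\subset\R^2$ be the exterior of a smooth Jordan curve, with $0\notin\overline\Omega$, and let $n$ be the unit normal on $\partial\Omega$ pointing into the obstacle. The subject of this paper is the system
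\begin{equation}\tag{NS}\label{NS}
\left\{\begin{array}{ll}
\partial_tu-\nu\Delta u+u\cdot\nabla u+\nabla p=0,\quad \opdiv u=0&\mbox{in}\ (0,\infty)\times\Omega\\
u=V&\mbox{on}\ (0,\infty)\times\partial\Omega\\
u\to V_\infty&\mbox{as}\ |x|\to\infty
\end{array}\right.
\end{equation}
with small viscosity $\nu>0$. The given field $V\in C^\infty(\overline\Omega)^2$ is bounded and satisfies
\begin{equation}\label{V}
\opdiv V=\oprot V=0\quad\mbox{in}\ \Omega,\qquad b:=V\cdot n>0\quad\mbox{on}\ \partial\Omega .
\end{equation}
The last condition says that fluid is sucked through every point of the wall. Since $V_1-iV_2$ is holomorphic, $V=V_\infty+O(|x|^{-1})$ for a constant vector $V_\infty$. The pair $(V,-|V|^2/2)$ is a stationary solution of \eqref{NS} for every $\nu$. Any positive smooth $b$, any $V_\infty$ and any circulation determine exactly one such $V$.

We ask whether $V$ attracts nearby solutions. The disturbance $v=u-V$ and its vorticity $\omega=\oprot v$ solve
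\begin{equation}\tag{NP}\label{NP}
\partial_tv-\nu\Delta v+u^\bot\omega+\nabla q=0,\quad \opdiv v=0,\quad v|_{\partial\Omega}=0,\quad v|_{t=0}=v_0 .
\end{equation}
The energy identity for \eqref{NP} contains the term $\int (v\cdot\nabla V)\cdot v$, which the dissipation does not control. Earlier results fall into three groups.
\begin{itemize}
\item $V_\infty=0$ and $V/\nu$ small. Outside the unit disk the model flow is $(\alpha x^\bot-\delta x)/|x|^2$. Its stability is due to Guillod \cite{Gu} for $\alpha=0$ and to Maekawa \cite{Ma1} for $\delta=0$. For the combined flow, Maekawa \cite{Ma2} treats disturbances in $L^2\cap L^q$ with $q<2$, and Higaki \cite{Hi} treats disturbances in $L^2$ when $\delta\ge0$. The works with $\alpha\neq0$ rest on explicit formulas in the disk. For $\delta=0$ they extend to nearby domains \cite{Hi19}.
\item $V_\infty\ne0$ and small Reynolds number. Maekawa \cite{Ma3} proves the stability of the small flows past an obstacle of Finn and Smith \cite{FS}.
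\item Small viscosity and bounded time. At a wall with suction the boundary layer has width $\nu$, and the inviscid limit can be justified on finite time intervals; see Temam and Wang \cite{TW} and Gie, Hamouda and Temam \cite{GHT}.
\end{itemize}
The paper \cite{Hi} detects a stabilizing effect of suction for small flows outside a disk. We show that suction stabilizes large flows around obstacles of any shape.

\subsection{Main results}

Let $\cX$ be the space of solenoidal $v_0\in C^2(\overline\Omega)^2$ which vanish on $\partial\Omega$ and at infinity and for which
$$
\|v_0\|_\cX:=\sup_{x\in\Omega}\,\jb{x}^4\big(|\omega_0(x)|+|\nabla\omega_0(x)|\big)<\infty,\qquad\omega_0=\oprot v_0 .
$$
We write $\Gamma_0=\int_\Omega\omega_0$ and $d(x)=\operatorname{dist}(x,\partial\Omega)$. The field $v_0$ has finite energy if and only if $\Gamma_0=0$. Each $v_0\in\cX$ generates a global solution of \eqref{NP}; see Subsection \ref{sub.sol}.

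\begin{theorem}\label{thm.main}
Let $V$ satisfy \eqref{V} with $V_\infty\neq0$. There are $\nu_0,\ep_0,C>0$, depending only on $\Omega$ and $V$, such that, if $0<\nu\le\nu_0$ and $\|v_0\|_\cX\le\ep_0$, then for all $t\ge0$
\begin{align*}
\|v(t)\|_{L^\infty}&\le C\|v_0\|_\cX\,\big(1+e^{-C/\nu}t\big)^{-\frac14},\\
|\omega(t,x)|&\le C\|v_0\|_\cX\,\big(1+\nu^{-1}e^{-d(x)/(C\nu)}\big)\big(1+e^{-C/\nu}t\big)^{-\frac34}.
\end{align*}
\end{theorem}

The theorem applies in particular to a wall at rest. Identify $\R^2$ with $\mathbb C$, and let $\Phi$ be the conformal map of $\Omega$ onto $\{|\zeta|>1\}$ with $\Phi(x)=x/\varrho+O(1)$ at infinity, $\varrho>0$.

\begin{corollary}\label{cor}
Let $\delta>2\varrho$. For all small $\nu$, the Navier-Stokes system with velocity $e_1$ at infinity and the purely normal boundary velocity
$$
u=|\Phi'|\,(\delta-2\varrho\,\Re\Phi)\,n\quad\mbox{on}\ \partial\Omega
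$$
has a stationary solution which is asymptotically stable in the sense of Theorem \ref{thm.main}.
\end{corollary}
Indeed, one takes $V=\nabla\varphi$ with $\varphi=\varrho\,\Re(\Phi-1/\Phi)-\delta\log|\Phi|$, which vanishes on $\partial\Omega$.

The exponentially long time scale in Theorem \ref{thm.main} is genuine.

\begin{theorem}\label{thm.meta}
In the setting of Theorem \ref{thm.main} there are $c,d_1,R>0$, depending only on $\Omega$ and $V$, with the following property. If $\omega_0$ is supported in $\{d\le d_1\}$, then
$$
\Big|\oint_{|x|=R}v(t)\cdot\dd x-\Gamma_0\Big|\le C\|v_0\|_\cX\,e^{-c/\nu}(1+t),\qquad t\ge0 .
$$
\end{theorem}
Such data with $\Gamma_0\ne0$ are obtained by cutting off the stream function $\log|\Phi|$ near the wall. The last result concerns flows at rest at infinity.

\begin{theorem}\label{thm.rest}
Let $V$ satisfy \eqref{V} with $V_\infty=0$. There are $\nu_0,\ep_0,C>0$, depending only on $\Omega$ and $V$, such that, if $0<\nu\le\nu_0$ and $\|v_0\|_\cX\le\ep_0$, then
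$$
\|v(t)\|_{L^\infty}\le C|\Gamma_0|+C\|v_0\|_\cX(1+t)^{-1},\qquad t\ge0 .
$$
Moreover, $\|v(t)\|_{L^\infty}\to0$ as $t\to\infty$ if and only if $\Gamma_0=0$.
\end{theorem}

\begin{remark}
\begin{enumerate}[(i)]
\item The radius $\ep_0$ does not shrink as $\nu\to0$. By comparison, the threshold proved in \cite{CLWZ} for plane Couette flow between no-slip walls is of order $\nu^{1/2}$.
\item The suction may be as weak as one likes compared with $V_\infty$, provided that the wall moves tangentially with $V$. An example is the potential $\varrho\,\Re(\Phi+1/\Phi)-\delta\log|\Phi|$ with any $\delta>0$.
\item All the fields $V+s\nabla^\bot\log|\Phi|$, $s\in\R$, are stationary Euler flows with the same $b$ and $V_\infty$. Thus there is no asymptotic stability at $\nu=0$. When $V_\infty\ne0$, Theorems \ref{thm.main} and \ref{thm.meta} show that viscosity selects one circulation, as in the Kutta condition, but only after an exponentially long time.
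\item Dividing the velocity by $\delta$ turns the flow $(\alpha x^\bot-\delta x)/|x|^2$ at unit viscosity into a flow with $\nu=1/\delta$. For any fixed ratio $\alpha/\delta$ and all large $\delta$, Theorem \ref{thm.rest} therefore shows that it attracts all finite-energy disturbances with $\|v_0\|_\cX\le\ep_0\delta$.
\item We do not treat impermeable walls, large disturbances, or general data in $L^2$. The boundary values must be those of an irrotational flow, so that uniform suction through a fixed wall in a stream is not covered. The questions on small flows raised in \cite[Remark 1.2]{Hi} lie in a different range of parameters and are not addressed here.
\end{enumerate}
\end{remark}

\subsection{Related results}

\noindent\underline{\it Flows through permeable walls.}
Miklav\v{c}i\v{c} \cite{Mi} reduces the nonlinear stability of the asymptotic suction profile in a half-space to the Orr-Sommerfeld equation. Morgulis and Yudovich \cite{MY} study how an inviscid flow through a bounded domain is stabilized by washing out vorticity. Washing out is also the fast part of our dynamics. For recent work on the inviscid limit at outflow boundaries see \cite{YMMV,MWW}.

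\smallskip
\noindent\underline{\it Stationary flows with large flux.}
Non-symmetric stationary solutions outside a disk with large suction are constructed by Higaki \cite{Hi22} and by Guo and Hillairet \cite{GH}.

\subsection{Outlined proof}

Since $\oprot V=0$, the vorticity solves
$$
\cL\omega=0,\qquad \cL:=\partial_t+u\cdot\nabla-\nu\Delta .
$$
We never linearize. All comparison functions are built from the true drift $u$, and the unknown to be controlled is the boundary value of $\omega$.

\noindent{\bf (I) A wall law.} We prove that $\nu\omega\approx bS$ on $\partial\Omega$, where $S$ is the vorticity per unit length in the boundary layer. The proof is by blow-up at scale $\nu$, in the spirit of Abe and Giga \cite{AG}. The limit problem is solved by the combination of unknowns that underlies Ukai's formula \cite{Uk}.

\noindent{\bf (II) An intrinsic time.} When $V_\infty\ne0$, a small part of the wall vorticity diffuses against the suction and is lost downstream. As in exit problems for small noise \cite{FW}, the rate of loss lies between $e^{-C/\nu}$ and $e^{-c/\nu}$. We do not compute it. We use its time integral $\tau$ as the clock for all decay estimates.

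\noindent{\bf (III) The circulation.} Up to small errors, $S$ is a positive multiple of the circulation $\Gamma$ around the obstacle. The delicate error is the velocity induced by the lost vorticity, for which we exploit a cancellation. When $\Gamma$ dominates the errors, the wall vorticity has the sign of $\Gamma$, and the maximum principle forces $|\Gamma|$ to decrease.

Section \ref{sec.pre} contains preliminaries. The three steps occupy Sections \ref{sec.wall}, \ref{sec.trans} and \ref{sec.non}. Appendix \ref{app.green} collects kernel bounds, and Appendix \ref{app.rest} proves Theorem \ref{thm.rest}.

\smallskip
\noindent{\bf Notations.} The constants $c,C>0$ depend only on $\Omega$ and $V$, unless a subscript indicates more, and $\nu$ is always small. We write $x^\bot=(-x_2,x_1)$, $\jb{x}=(1+|x|^2)^{1/2}$, $B_R=\{|x|<R\}$ and $\|\cdot\|_p=\|\cdot\|_{L^p(\Omega)}$. Integrals without a domain are over $\Omega$. We fix a smooth nonincreasing function $\chi$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$, and we set $\cL^*=\partial_t+u\cdot\nabla+\nu\Delta$.

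\section{Preliminaries}\label{sec.pre}

\subsection{Solutions and linear theory}\label{sub.sol}

Let $U$ be a smooth solenoidal field which vanishes near $\partial\Omega$ and equals $x^\bot/(2\pi|x|^2)$ for large $|x|$. Then $v_0-\Gamma_0U\in W^{2,q}(\Omega)$ for $2\le q<\infty$. The equation for $v-\Gamma_0U$ is the Navier-Stokes system with smooth bounded linear terms and a smooth compactly supported force. The classical two-dimensional theory \cite{La,So} and $L^q$ regularity for the Stokes system give a unique global solution with $v-\Gamma_0U\in W^{2,1}_q((0,T)\times\Omega)$ for all $T<\infty$ and $2\le q<\infty$. It is smooth for $t>0$, and $v$ is continuous in time with values in $C^1_b(\overline\Omega)$. By comparison, $|\omega|\le C_{T,\nu,v_0}\jb{x}^{-4}$ for $t\le T$. This justifies the integrations by parts at infinity below.

We use two linear results. First, let $D\subset\R^2$ be a smooth bounded domain and $1<q<\infty$. A solution $z$ of the nonstationary Stokes system in $(0,T)\times D$ with zero boundary values and force $F$ satisfies \cite{GS}
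\begin{equation}\label{maxreg}
\|z\|_{W^{2,1}_q}\le C_{D,T,q}\big(\|F\|_{L^q}+\|z(0)\|_{W^{2,q}}\big).
\end{equation}
Second, let $\cU(t,s)$ be the solution operator of $\cL f=0$ in $\Omega$ with zero boundary values. It preserves positivity and is a contraction in each $L^p$. Nash's argument \cite{Na}, in which a solenoidal drift drops out, gives
\begin{equation}\label{nash}
\|\cU(t,s)f\|_\infty\le C\big(\nu(t-s)\big)^{-1/p}\|f\|_p,\qquad p=1,2 .
\end{equation}
The same holds for any other bounded solenoidal drift.

\subsection{Identities for the vorticity}

On $\partial\Omega$ the equation \eqref{NP} reads $(u\omega-\nu\nabla\omega)^\bot=-\nabla q$. Hence the total flux of $u\omega-\nu\nabla\omega$ through $\partial\Omega$ is zero. Consequently, if $\Theta(t,y)$ is smooth with bounded derivatives and independent of $y$ near $\partial\Omega$, then
\begin{equation}\label{weak}
\frac{\dd}{\dd t}\int\omega\,\Theta=\int\omega\,\cL^*\Theta .
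\end{equation}
In particular $\int\omega=\Gamma_0$ at all times.

Write $v=\nabla^\bot\psi$ with $\psi=|\nabla\psi|=0$ on $\partial\Omega$. Let $G(x,y)\ge0$ be the Dirichlet Green function of $\Omega$. Let $P(y,x)$, for $y\in\Omega$ and $x\in\partial\Omega$, be the Poisson kernel, and put $P_\infty(x)=P(\infty,x)>0$. Then
\begin{equation}\label{stream}
\psi(x)=-\int\big(G(x,y)-G(x,\infty)\big)\omega(y)\dd y .
\end{equation}
By Green's formula, $\omega$ is orthogonal to the harmonic functions vanishing at infinity. This is the classical vorticity form of the no-slip condition \cite{QV}. Thus
\begin{equation}\label{orth}
\int\frac{\omega(y)}{y}\dd y=0,\qquad\int\omega(y)\big(P(y,x)-P_\infty(x)\big)\dd y=0\quad(x\in\partial\Omega).
\end{equation}

\subsection{The layer profile}

Fix $d_0\in(0,\frac12)$ and $c_0\in(0,\frac18)$ so small that $d$ is smooth and $V\cdot\nabla d\le-3c_0$ in $\{d\le2d_0\}$. Put
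$$
E(x)=\frac1\nu\,\chi\Big(\frac{d(x)}{d_0}\Big)e^{-c_0d(x)/\nu},\qquad J(x,y)=\frac{\nu}{|x-y|(|x-y|+\nu)} .
$$
The measure $(1+d/\nu)E\dd y$ has bounded support, and it gives any disk of radius $r$ a mass at most $C\min\{r,r^2/\nu\}$. Summing over dyadic annuli around $x$, we get
\begin{equation}\label{J}
\int E\le C,\qquad\int J(x,y)\Big(1+\frac{d(y)}\nu\Big)E(y)\dd y\le C\jb{x}^{-1}.
\end{equation}

\begin{lemma}\label{lem.BS}
If $|\omega|\le aE+r$ with a constant $a\ge0$ and a function $r\ge0$, then
$$
|v(x)|\le\frac{Ca}{\jb{x}}+C\int\frac{r(y)}{|x-y|}\dd y\le Ca+C\|r\|_1^{\frac12}\|r\|_\infty^{\frac12}.
$$
\end{lemma}
\begin{proof}
Differentiate \eqref{stream}. By \eqref{G1} the kernel is at most $C|x-y|^{-1}$. By \eqref{G2} it is at most $C(1+d(y)/\nu)J(x,y)+C\jb{x}^{-1}$ on the support of $E$. Now use \eqref{J}.
\end{proof}

\section{Analysis of the boundary layer}\label{sec.wall}

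In this section $V_\infty$ is arbitrary. We define the strength of the layer by
$$
S(t,x)=\int_{\{d<\sqrt\nu\}}\omega(t,y)P(y,x)\dd y,\qquad x\in\partial\Omega .
$$

\begin{proposition}\label{prop.wall}
For every $\eta>0$ there is $a_0>0$ with the following property. Let $\nu\le a_0$, $a>0$ and $t_0\ge0$. Suppose that, for $\max\{0,t_0-1\}\le t\le t_0$,
\begin{equation}\label{hyp}
\|v(t)\|_\infty\le a_0,\qquad|\omega(t)|\le a(E+1),\qquad\int|\omega(t,y)|\jb{y}^{-2}\dd y\le a .
\end{equation}
If $t_0\le1$, suppose also that $\|v_0\|_\cX\le a$. Then
$$
|\nu\omega(t_0,x)-b(x)S(t_0,x)|\le\eta a,\qquad x\in\partial\Omega .
$$
\end{proposition}

\begin{proof}
Suppose that the conclusion fails at points $(t_0,x_0)$ along a sequence with $a_0\to0$. We suppress the index and pass to subsequences freely. All times considered lie in the interval where \eqref{hyp} holds.

\smallskip
\noindent{\it Step 1: bounds at scale $\nu$.} We claim that, for each $\Lambda\ge1$,
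\begin{equation}\label{local}
|v|+|\partial_t\psi|\le C_\Lambda a\quad\mbox{in}\ \{d\le\Lambda\nu\}.
\end{equation}
By \eqref{J} and \eqref{hyp}, $\int J(x,y)|\omega(y)|\dd y\le Ca$ if $d(x)\le1$. The zero extension of $v$ is given by the Biot-Savart law in $\R^2$. Let $d(x)\le\Lambda\nu$, and let $x'\in\partial\Omega$ be nearest to $x$. Then
$$
|v(x)|=|v(x)-v(x')|\le\int\frac{|x-x'|\,|\omega(y)|}{|x-y||x'-y|}\dd y\le C_\Lambda\int\big(J(x,y)+J(x',y)\big)|\omega(y)|\dd y .
$$
This bounds $v$. Since $\int\omega$ is constant, \eqref{stream} and $\cL\omega=0$ give
$$
\partial_t\psi(x)=\nu\omega(x)-\nu\int_{\partial\Omega}P(x,y)\omega(y)\dd s_y-\int\nabla_yG(x,y)\cdot u(y)\,\omega(y)\dd y .
$$
Here $\nu|\omega|\le2a$, and $|\nabla_yG|\le C_\Lambda J$ by \eqref{G2} and the symmetry of $G$. This proves \eqref{local}.

\smallskip
\noindent{\it Step 2: compactness.} We flatten the wall conformally and rescale:
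$$
X+iY=\frac{i}{\nu|\Phi'(x_0)|}\log\frac{\Phi(x)}{\Phi(x_0)},\quad T=\frac{t-t_0}\nu,\quad\Psi=\frac{\psi}{a\nu},\quad w=\frac{\nu\omega}a .
$$
The fluid occupies $Y>0$, and $d/\nu\to Y$ locally uniformly. The time ranges over $[-T_\nu,0]$, where $T_\nu=\min\{1,t_0\}/\nu\to T_*\in[0,\infty]$. In these variables
$$
w=j\Delta\Psi,\qquad\partial_T\Delta\Psi=\Delta w-\opdiv(\tilde uw),\qquad\Psi=|\nabla\Psi|=0\ \mbox{on}\ Y=0 .
$$
On bounded sets $j=1+O(\nu)$ with all derivatives, and $\tilde u$ converges uniformly to a constant vector $(b',-b_0)$ with $b_0=\lim b(x_0)\ge3c_0$.

Fix $q>4$. By \eqref{hyp}, \eqref{local} and elliptic regularity, on each half-disk $\partial_T\Psi$ is bounded and $\Psi$ is bounded in $W^{2,q}$, uniformly in $T$. Let $\phi(T,X,Y)$ be a smooth cutoff and $\Psi_1=\phi\Psi$. Then
$$
(\partial_T-\Delta)\Delta\Psi_1=\Delta\big((j-1)\Delta\Psi_1\big)+\opdiv F_1+F_0 ,
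$$
where $F_0,F_1$ vanish off the support of $\phi$ and are bounded by $C_\phi(|\partial_T\Psi|+\sum_{l\le2}|\nabla^l\Psi|)$. Take a fixed smooth, bounded, simply connected domain $D\subset\{Y>0\}$ which contains the part of the spatial support of $\phi$ in $Y>0$, and write $F_0$ as a divergence. Then $\nabla^\bot\Psi_1$ solves the Stokes system in $D$ with zero boundary values and a force of $L^q$ norm at most $C_\phi(1+\nu\|\nabla^3\Psi_1\|_{L^q})$.

If $T_*=\infty$, the initial value is zero. If $T_*<\infty$, then $-T_\nu$ corresponds to $t=0$, where $|w|+|\nabla w|\le C\nu$, so the initial value is bounded in $W^{2,q}$. By \eqref{maxreg} and absorption, $\nabla^\bot\Psi_1$ is bounded in $W^{2,1}_q$. When $T_\nu<1$, we apply this on an interval of unit length, extending the force by zero for $T>0$.

Thus $w$ is locally uniformly H\"older continuous, up to the wall and up to both ends of the time interval. It converges locally uniformly to a limit, still called $w$, with
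\begin{equation}\label{limit}
\partial_Tw+b'\partial_Xw-b_0\partial_Yw=\Delta w,\qquad|w|\le e^{-c_0Y},
\end{equation}
and $w(-T_*)=0$ if $T_*<\infty$.

\smallskip
\noindent{\it Step 3: the limit of $S$.} Let $p_Y(X)=\pi^{-1}Y/(X^2+Y^2)$, and set
$$
Q(T,\cdot,Y)=\int_0^\infty p_{Y'}*w(T,\cdot,Y+Y')\dd Y' .
$$
This function is continuous, satisfies $|Q|\le Ce^{-c_0Y}$, and solves the equation in \eqref{limit}. By \eqref{P1},
$$
\int_{\{d<l\}}P(y,x)\dd y\le Cl\quad(l\le1),\qquad\int_{\{|x-y|>\Lambda\nu\}}P(y,x)E(y)\dd y\le\frac C\Lambda .
$$
Moreover, $\nu P$ converges in the new variables to the kernel of the half-plane. Hence $S/a\to Q(T,X,0)$.

We claim that $Q(T,X,0)$ is a constant $s$. Fix $l\in(0,d_0)$ and put $S_l=\int\omega\,\chi(d/l)P\dd y$. Then $|S-S_l|\le(Cl+o(1))a$. By \eqref{orth},
$$
S_l(t,x)=\int\omega\,\Theta_x\dd y,\qquad\Theta_x(y)=P_\infty(x)-\big(1-\chi(d(y)/l)\big)P(y,x).
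$$
The function $\Theta_x$ is constant near the wall, and $|\cL^*\Theta_x|\le C_l\jb{y}^{-2}$. So \eqref{weak} and \eqref{hyp} give $|\partial_tS_l|\le C_la$. By \eqref{orth} we may also add to $\Theta_x$ the function $\Re(\mathfrak c(x)/y)$ from \eqref{P2}. The tangential derivative in $x$ of the sum is $O_l(\jb{y}^{-2})$. Thus $S_l/a$ is Lipschitz in $(t,x)$ with constant $C_l$. In the limit, the oscillation of $Q(\cdot,\cdot,0)$ is at most $Cl$. Letting $l\to0$ proves the claim.

\smallskip
\noindent{\it Step 4: the limit profile.} The function $Q-se^{-b_0Y}$ solves the equation in \eqref{limit}, vanishes on $Y=0$ and is $O(e^{-c_0Y})$. If $T_*=\infty$, we compare it with multiples of the solution $e^{-c_0Y-c_0(b_0-c_0)(T-T_1)}$ and let $T_1\to-\infty$. This shows that it vanishes. If $T_*<\infty$, then $Q(-T_*)=0$, so $s=0$, and it vanishes by uniqueness.

By the semigroup property of $p_Y$,
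$$
Q(Y)-p_{l}*Q(Y+l)=\int_0^lp_{Y'}*w(Y+Y')\dd Y' .
$$
Dividing by $l$ and letting $l\to0$, we find $w=b_0se^{-b_0Y}$. Hence $(\nu\omega-bS)(t_0,x_0)/a\to0$, which is a contradiction.
\end{proof}

\section{Quantitative analysis of vorticity transport}\label{sec.trans}

In this section and the next, $V_\infty\neq0$. After a rotation and a change of units, $V_\infty=e_1$. Fix $R\ge1$ such that $B_R$ contains the obstacle and $\{d\le2d_0\}$, and $|V-e_1|\le\frac18$ outside $B_R$. We work on an interval $[0,t_\sharp]$ on which $\|v\|_\infty\le c_0$. Then
\begin{equation}\label{drift}
u\cdot\nabla d\le-2c_0\quad\mbox{in}\ \{d\le2d_0\},\qquad u_1\ge\tfrac34\quad\mbox{outside}\ B_R .
\end{equation}
We set
$$
\ep=\|v_0\|_\cX,\qquad\lambda=\nu^2,\qquad t_*=\nu^{-4},\qquad\kappa=e^{-c_0d_0/(2\nu)},
$$
and we use the norm $\|f\|_*=\|e^{-\lambda x_1}f\|_1+\|e^{-\lambda x_1}f\|_\infty$.

Let $\xi=\xi(x_1)$ be the multiple of $\int_{x_1}^\infty(1-\chi(z-R+1))e^{-z}\dd z$ which equals $1$ for $x_1\le R$. Then $\xi''\le|\xi'|$ and $\xi\le Ce^{-\lambda x_1}$. The function
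$$
m:=-\cL^*\xi\qquad\mbox{satisfies}\qquad\tfrac12|\xi'|\le m\le Ce^{-x_1}\mathbf 1_{\{x_1\ge R\}} .
$$
For a solution $f$ of $\cL f=0$, the number $\int fm$ is the rate at which $f$ is lost downstream. Note that $\int|f|m\le C\|f\|_*$.

\subsection{Vorticity from the initial data}

\begin{lemma}\label{lem.flush}
We have $\|\cU(t,s)f\|_*\le Ce^{-\lambda(t-s)/2}\|f\|_*$.
\end{lemma}
\begin{proof}
We may take $s=0$ and $f\ge0$. The function $z=e^{-\lambda x_1}\cU(t,0)f$ solves
$$
\partial_tz+(u-2\nu\lambda e_1)\cdot\nabla z-\nu\Delta z=-(\lambda u_1-\nu\lambda^2)z\le-\tfrac23\lambda z+C\lambda\mathbf 1_{B_R}z .
$$
Since $z=0$ on $\partial\Omega$, the Poincar\'e inequality gives $C\lambda\int_{B_R}z^2\le\nu\|\nabla z\|_2^2$. Hence $\|z(t)\|_2\le e^{-2\lambda t/3}\|f\|_*$. We now treat $C\lambda\mathbf 1_{B_R}z$ as a source. The Duhamel formula, the $L^1$ contraction and \eqref{nash} with $p=2$ yield
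$$
\|z(t)\|_1+\|z(t)\|_\infty\le Ce^{-2\lambda t/3}\big(1+\lambda t+\lambda\sqrt{t/\nu}\big)\|f\|_*\le Ce^{-\lambda t/2}\|f\|_* . \qedhere
$$
\end{proof}

From now on, $f(t)=\cU(t,0)|\omega_0|$.

\begin{lemma}\label{lem.f}
We have $\|f(t)\|_1\le C\ep$ and, for $l\ge0$,
\begin{align}
\int_{\{x_1<t/4-l\}}f(t)&\le C\ep\big(1+\lambda(t+l)\big)^{-2},\label{f1}\\
\|f(t)\|_\infty+\int f(t)\big(\xi+\jb{x}^{-1}\big)&\le C\ep(1+\lambda t)^{-1}.\label{f2}
\end{align}
\end{lemma}
\begin{proof}
Split $|\omega_0|$ along the circle $|x|=(t+l)/8$. The outer part has mass at most $C\ep(1+t+l)^{-2}$. The inner part has norm $\|\cdot\|_*$ at most $C\ep e^{\lambda(t+l)/8}$. By Lemma \ref{lem.flush}, it contributes at most $C\ep e^{-\lambda(t+l)/8}$ to the integral in \eqref{f1}. This proves \eqref{f1}. The case $l=0$, the contraction property and \eqref{nash} give \eqref{f2}.
\end{proof}

\subsection{Vorticity from the wall}

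Let $h$ be the bounded solution of $\cL h=0$ with $h=1/\nu$ on $\partial\Omega$ and $h(0)=0$. Its rate of loss is
$$
k(t)=\int h(t)m(t)\ge0 .
$$

\begin{lemma}\label{lem.h}
There is $r\ge0$ with $r(0)=0$ and $\|r\|_\infty+\|r\|_*\le\kappa$ such that $\cL(E+r)\ge0$ and $h\le E+r$. Moreover, $k\le\kappa$, and $k(t)\ge e^{-C/\nu}$ for $t\ge t_*$.
\end{lemma}
\begin{proof}
In $\{d\le d_0\}$, \eqref{drift} gives $\cL E=c_0\nu^{-1}E\,(-u\cdot\nabla d-c_0+\nu\Delta d)\ge0$. Elsewhere $|\cL E|\le C\nu^{-2}\kappa^2\mathbf 1_{B_R}$. Put
$$
r(t)=C\nu^{-2}\kappa^2\int_0^t\cU(t,s)\mathbf 1_{B_R}\dd s .
$$
Then $\|r\|_*\le C\nu^{-4}\kappa^2$ by Lemma \ref{lem.flush}. The same bound holds for $\|r\|_\infty$, by the maximum principle outside $B_R$. Comparison gives $h\le E+r$. Since $Em=0$, we get $k\le\kappa$.

For the lower bound, let $\rho=|\Phi|$ and $\rho_1=2\sup_{\Omega\cap B_{R+3}}\rho$. The function $\log\rho$ is harmonic and has no critical point. Hence, for a large constant $C_1$,
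$$
\underline h=\nu^{-1}\big(\rho^{-C_1/\nu}-\rho_1^{-C_1/\nu}\big)_+
$$
is a subsolution, and $h(t)\ge\underline h-\cU(t,0)\underline h$. We have $\int\underline h\,m\ge e^{-C/\nu}$. For $t\ge t_*$, Lemma \ref{lem.flush} gives $\|\cU(t,0)\underline h\|_*\le C\nu^{-1}e^{-1/(2\nu^2)}$, which is negligible in comparison.
\end{proof}

Let $\beta_0$ and $\beta_1$ be the minimum and the maximum of $bP_\infty$ on $\partial\Omega$, and put $c_1=\min\{1,\beta_0/8\}$. We define the intrinsic time and the decay factor by
$$
\tau(t)=c_1\int_0^tk(s)\dd s,\qquad\theta(t)=(1+\tau(t))^{-\frac34}.
$$
For $s\le t$ we have
\begin{equation}\label{slow}
\tau(t)-\tau(s)\le\kappa(t-s),\qquad\theta(s)\le\theta(t)\big(1+\kappa(t-s)\big)^{\frac34},\qquad(1+\lambda t)^{-1}\le\theta(t).
\end{equation}
Let $g$ be the bounded solution of $\cL g=0$ with $g=\theta/\nu$ on $\partial\Omega$ and $g(0)=0$. Put $\ell=\int gm$.

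\begin{lemma}\label{lem.g}
\begin{enumerate}[(1)]
\item We have $\ell\le3\theta k$.
\item The function $r_g=(g-2\theta E)_+$ satisfies $\|r_g\|_\infty+\|r_g\|_*\le\nu\theta$ and $\|r_g\|_1\le C(1+\tau)^{1/4}$.
\item If $\Theta\ge0$ is nonincreasing on $[R,\infty)$ and $\Theta''\le-4\Theta'$, then
$$
\int g(t)(1-\xi)\Theta(x_1)\le\int_0^t\ell(s)\,\Theta\Big(R+\frac{t-s}2\Big)\dd s .
$$
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Split the boundary values of $g$ into their restrictions to the intervals $(t-(i+1)t_*,t-it_*]$, $i\ge0$. By \eqref{slow}, the $i$-th restriction generates at time $t$ at most $(i+2)\theta(t)\,\cU(t,t-it_*)h(t-it_*)$. Since $\|h\|_*\le C/\nu$, Lemma \ref{lem.flush} gives
\begin{equation}\label{memory}
g(t)\le2\theta(t)h(t)+\tilde r,\qquad\|\tilde r\|_*\le e^{-1/(3\nu^2)}\theta(t),
\end{equation}
with $\tilde r=0$ if $t\le t_*$. The lower bound on $k$ now implies (1).

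(2) By \eqref{memory} and Lemma \ref{lem.h}, $\|r_g\|_*\le3\kappa\theta$, and so $\int g\xi\le C\theta$. By (1),
$$
\int g(1-\xi)=\int_0^t\ell\dd s\le C(1+\tau)^{\frac14}.
$$
Hence $\|g\|_1\le C(1+\tau)^{1/4}$. If $\tau(t)\le1$, then $g\le h\le2\theta h$, so that $\|r_g\|_\infty\le2\kappa\theta$. Otherwise choose $t_1$ with $1+\tau(t_1)=(1+\tau(t))/2$. Comparison gives
$$
g(t)\le2\theta(t)h(t)+\cU(t,t_1)g(t_1).
$$
By \eqref{slow}, $t-t_1\ge(1+\tau(t))/(2\kappa)$. So \eqref{nash} bounds the last term by $C\nu^{-1}\kappa\,\theta(t)$, and (2) follows.

(3) Evaluate $\Theta$ at $x_1+(t-s)/2$ and differentiate in $s$:
$$
\frac{\dd}{\dd s}\int g(1-\xi)\Theta=\int g\Big[(1-\xi)\big((u_1-\tfrac12)\Theta'+\nu\Theta''\big)-2\nu\xi'\Theta'+m\Theta\Big].
$$
By \eqref{drift}, only the last term can be positive. Integration in $s$ gives (3).
\end{proof}

\section{Nonlinear estimate}\label{sec.non}

We now assume that, for some constant $A$ with $\ep\le A\le1$,
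\begin{equation}\label{boot}
\|v(t)\|_\infty\le c_0,\qquad\nu\|\omega(t)\|_{L^\infty(\partial\Omega)}\le A\theta(t),\qquad0\le t\le t_\sharp .
\end{equation}
The constants $C$ do not depend on $A$ or $t_\sharp$. By comparison,
\begin{equation}\label{split}
\omega=\omega^0+\omega^1,\qquad\omega^0=\cU(t,0)\omega_0,\qquad|\omega^0|\le f,\qquad|\omega^1|\le Ag .
\end{equation}
Lemmas \ref{lem.BS}, \ref{lem.f} and \ref{lem.g} (2) give
\begin{equation}\label{size}
\|v\|_\infty\le CA(1+\tau)^{-\frac14},\qquad|\omega|\le CA\theta(E+1),\qquad\int|\omega|\xi\le CA\theta .
\end{equation}
By Lemma \ref{lem.g} (1), (3) and \eqref{slow},
$$
\int g(1-\xi)x_1^{-2}\le C\kappa\int_0^t\frac{\theta(s)\dd s}{(1+t-s)^{2}}\le C\kappa\theta .
$$
Together with \eqref{f2}, this yields
\begin{equation}\label{far2}
\int|\omega|(1-\xi)\jb{y}^{-2}\le C(\ep+\nu A)\theta .
\end{equation}

\subsection{Influence of the wake}

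The wake acts on the wall through the kernel $1/y$. Taking absolute values would lose a factor that grows logarithmically in time. The next lemma avoids this loss by using the fact that the wall emits no net vorticity.

\begin{lemma}\label{lem.wake}
We have $\displaystyle\Big|\int\omega(t,y)\frac{1-\xi}{y}\dd y\Big|\le C(\ep+\nu A)\theta(t)$.
\end{lemma}
\begin{proof}
Let $L=1/\lambda$ and $H(y)=(1-\chi(y_1/L))/y$. The difference $(1-\xi)/y-H$ vanishes in $B_R$ and is at most $C\min\{\jb{y}^{-1},e^{-\lambda y_1}\}$. By \eqref{f2} and Lemma \ref{lem.g} (2), it is enough to estimate $\int\omega(t)H$.

We transport $H$ backward with the uniform stream and freeze it near the obstacle:
$$
\Theta(s,y)=H\Big(\big(1-\chi(|y|/R)\big)y+(t-s)e_1\Big),\qquad0\le s\le t .
$$
Then $\Theta(t)=H$, and $\Theta$ is admissible in \eqref{weak}. Put $D=L+|y_1+t-s|$. We have $|\nabla^iH|\le Cy_1^{-1-i}\mathbf 1_{\{y_1\ge L\}}$ for $i\le2$, and $|u-e_1|\le C\jb{y}^{-1}+\|v\|_\infty$. Hence, by \eqref{size},
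$$
|\Theta|\le\frac CD,\qquad|\cL^*\Theta|\le\frac C{D^2}\Big(\frac1{\jb{y}}+\frac1D+\sigma(s)\Big),\qquad\sigma:=(1+\tau)^{-\frac14}.
$$
In particular $\int|\omega_0||\Theta(0)|\le C\ep(1+t)^{-1}$. It remains to bound $\int_0^t\!\int(f+Ag)|\cL^*\Theta|$, which we split into three parts.

{\it The part $f$.} If $y_1\ge s/4-(t-s)/2$, then $D\ge L+t/4$. On the complement we use $D\ge L$ and \eqref{f1}. Thus $\int f(s)D^{-2}\le C\ep(L+t)^{-2}$, and the time integral is at most $C\ep\theta(t)$.

{\it The part $g\xi$.} For $y_1\ge0$ we have $D\ge L+t-s$. For $y_1<0$ we have $L+t-s\le D(1+\lambda|y_1|)$. In both cases $\xi D^{-2}\le Ce^{-\lambda y_1}(L+t-s)^{-2}$. Since $\int ge^{-\lambda y_1}\le C\theta$, \eqref{slow} bounds this part by
$$
CA\int_0^t\frac{\theta(s)\dd s}{(L+t-s)^2}\le\frac{CA\theta(t)}L .
$$

{\it The part $g(1-\xi)$.} Here $y_1\ge R$, so $|\cL^*\Theta|\le C(L+y_1+t-s)^{-2}(y_1^{-1}+\sigma(s))$. This function of $y_1$ satisfies the assumptions of Lemma \ref{lem.g} (3). As $\sigma$ is nonincreasing,
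$$
\int g(s)(1-\xi)|\cL^*\Theta|\le C\int_0^s\frac{\ell(s')}{(1+t-s')^2}\Big(\frac1{1+s-s'}+\sigma(s')\Big)\dd s' .
$$
After integration in $s$, we are left with
$$
C\int_0^t\frac{\ell(s')\log(2+t-s')}{(1+t-s')^2}\dd s'+C\int_0^t\frac{\ell(s')\sigma(s')}{1+t-s'}\dd s' .
$$
The first integral is at most $C\kappa\theta(t)$ by \eqref{slow}. In the second we substitute $z=\tau(s')$ and write $\tau=\tau(t)$. Since $\ell\sigma\le3k/(1+z)$ and $t-s'\ge(\tau-z)/\kappa$, it is at most
$$
C\kappa\int_0^\tau\frac{\dd z}{(1+z)(\kappa+\tau-z)}=C\kappa\,\frac{\log(1+\tau)+\log(1+\tau/\kappa)}{1+\kappa+\tau}\le C\nu\theta(t). \qedhere
$$
\end{proof}

We measure the circulation around the obstacle by
$$
\Gamma(t)=\int\omega(t)\,\xi .
$$

\begin{proposition}\label{prop.slip}
We have $|S-P_\infty\Gamma|\le C(\ep+\nu A)\theta$ on $[0,t_\sharp]\times\partial\Omega$.
\end{proposition}
\begin{proof}
By \eqref{orth},
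$$
S-P_\infty\Gamma=-\int_{\{d>\sqrt\nu\}}\omega\,\xi P\dd y-\int\omega(1-\xi)(P-P_\infty)\dd y .
$$
In the first integral $E\le\nu$ and $P\le C(1+|x-y|^{-1})$, so \eqref{f2} and Lemma \ref{lem.g} (2) give the required bound. In the second we insert \eqref{P2} and use Lemma \ref{lem.wake} and \eqref{far2}.
\end{proof}

\subsection{Proof of Theorem \ref{thm.main}}

We may assume $\ep>0$. By Proposition \ref{prop.slip} and \eqref{f2}, there is $M\ge1$, depending only on $\Omega$ and $V$, such that \eqref{boot} implies
$$
b\,|S-P_\infty\Gamma|\le M(\ep+\nu A)\theta,\qquad\int f\xi\le M\ep\theta .
$$
We fix
$$
N=16M\max\{1,\beta_0^{-1}\},\qquad K=2(\beta_1N+3M),\qquad A=K\ep .
$$
For small $\ep$, both inequalities in \eqref{boot} are strict at $t=0$. We show that, if they hold on $[0,t_\sharp]$, then they hold there with an extra factor $\frac12$. By continuity they then hold for all time. For the first inequality this follows from \eqref{size} when $\ep_0$ is small.

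By \eqref{size} and \eqref{far2}, Proposition \ref{prop.wall} applies at each $t_0\le t_\sharp$ with $a=CA\theta(t_0)$. We take $\eta=1/(CK)$, and then $\nu_0$ and $\ep_0$ small, with $\nu_0K\le1$. This gives
\begin{equation}\label{law}
|\nu\omega-bP_\infty\Gamma|\le3M\ep\theta\quad\mbox{on}\ [0,t_\sharp]\times\partial\Omega .
\end{equation}
It now suffices to prove $|\Gamma|\le N\ep\theta$, because \eqref{law} then gives $\nu|\omega|\le A\theta/2$ on the wall. Put
$$
\Gamma_\pm=\pm\Gamma+\int f\xi .
$$
We have $\Gamma'=-\int\omega m$ by \eqref{weak}. Also $(\int f\xi)'\le-\int fm$, since $f\ge0$ vanishes on the wall. By \eqref{split},
\begin{equation}\label{ode}
\Gamma_\pm'\le\mp\int\omega^1m,\qquad\Gamma_\pm(0)\le2M\ep .
\end{equation}

We claim that $\Gamma_\pm<N\ep\theta$ on $[0,t_\sharp]$. Suppose that equality first occurs at time $t_1$, say for $\Gamma_+$, and put $\theta_1=\theta(t_1)$. By \eqref{ode} and Lemma \ref{lem.g} (1), $\Gamma_+'\le3K\ep\kappa\theta$. Since $\kappa t_*\to0$ as $\nu\to0$, we have
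$$
\theta\le\tfrac43\theta_1,\qquad\Gamma_+\ge(N-1)\ep\theta_1\qquad\mbox{on}\ I=[\max\{0,t_1-t_*\},t_1].
$$
In view of the bound on $\Gamma_+(0)$, this forces $t_1>t_*$. It also gives $\Gamma\ge N\ep\theta_1/2$ on $I$. Hence, by \eqref{law},
$$
\nu\omega\ge\mu:=\tfrac14\beta_0N\ep\theta_1\quad\mbox{on}\ I\times\partial\Omega .
$$
Thus $\omega^1-\mu h$ solves $\cL(\omega^1-\mu h)=0$ and is nonnegative on $I\times\partial\Omega$. At time $t_1-t_*$ its norm $\|\cdot\|_*$ is at most $C\mu/\nu$. By comparison, Lemma \ref{lem.flush} and the lower bound on $k$, we obtain at time $t_1$
$$
\int\omega^1m\ge\mu k-C\mu\nu^{-1}e^{-1/(2\nu^2)}\ge\tfrac12\mu k>0 .
$$
Since $\theta'\ge-\frac34c_1k\theta$ and $c_1\le\beta_0/8$, it follows from \eqref{ode} that
$$
(\Gamma_+-N\ep\theta)'(t_1)\le\big(-\tfrac18\beta_0+\tfrac34c_1\big)N\ep\theta_1k(t_1)<0 .
$$
This is impossible at a first time of equality. The case of $\Gamma_-$ is the same with $-\omega$ in place of $\omega$. The claim follows, and with it \eqref{boot} for all time.

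Finally, Lemma \ref{lem.h} gives $1+\tau(t)\ge c(1+e^{-C/\nu}t)$, so \eqref{size} yields both estimates of the theorem. \qed

\subsection{Proof of Theorem \ref{thm.meta}}

Take $d_1=d_0/4$. Then $\nu E\ge\kappa^{1/2}$ on the support of $\omega_0$, and $\nu|\omega|\le K\ep$ on the wall. By Lemma \ref{lem.h} and comparison, $|\omega|\le\ep\kappa^{-1/2}(E+r)$. Since $E$ vanishes outside $B_R$, we get $\|\omega\mathbf 1_{\{|x|>R\}}\|_*\le\ep\kappa^{1/2}$. Hence
$$
|\Gamma'|+\Big|\Gamma-\int_{\Omega\cap B_R}\omega\Big|\le C\ep\kappa^{\frac12}.
$$
The last integral is the circulation of $v$ along $|x|=R$, and $\Gamma(0)=\Gamma_0$. This proves the theorem. \qed

\appendix

\section{Green function and Poisson kernel}\label{app.green}

The map $\Phi$ is smooth up to the boundary and bi-Lipschitz. With $\zeta=\Phi(x)$ and $z=\Phi(y)$,
$$
G(x,y)=\frac1{2\pi}\log\Big|\frac{\zeta\bar z-1}{\zeta-z}\Big|,\qquad P(y,x)=\frac{|\Phi'(x)|}{2\pi}\,\frac{|z|^2-1}{|z-\zeta|^2}.
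$$
In particular $G(x,\infty)=\frac1{2\pi}\log|\zeta|$ and $P_\infty=|\Phi'|/(2\pi)$. Differentiation gives
$$
4\pi\partial_\zeta\big(G(x,y)-G(x,\infty)\big)=\frac1{\zeta(\zeta\bar z-1)}-\frac1{\zeta-z},\qquad4\pi\partial_\zeta G=\frac{1-|z|^2}{(\zeta\bar z-1)(\zeta-z)} .
$$
Since $|\zeta\bar z-1|\ge\max\{|\zeta-z|,|z|-1\}$, we obtain
\begin{align}
\big|\nabla_x\big(G(x,y)-G(x,\infty)\big)\big|&\le\frac C{|x-y|},\label{G1}\\
|\nabla_xG(x,y)|&\le\frac{Cd(y)}{|x-y|(|x-y|+d(y))}\qquad\mbox{if}\ d(y)\le1 .\label{G2}
\end{align}
The formula for $P$ gives
\begin{align}
P(y,x)&\le C+\frac C{|x-y|},\qquad P(y,x)\le\frac{Cd(y)}{|x-y|^2}\quad\mbox{if}\ d(y)\le1,\label{P1}\\
P(y,x)&=P_\infty(x)+\Re\frac{\mathfrak c(x)}y+O(|y|^{-2})\qquad\mbox{as}\ |y|\to\infty,\label{P2}
\end{align}
where $\mathfrak c=2\varrho P_\infty\Phi$. The expansion may be differentiated in $y$, and tangentially in $x$.

\section{Proof of Theorem \ref{thm.rest}}\label{app.rest}

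Let $V_\infty=0$, $\ep=\|v_0\|_\cX>0$, $\rho=|\Phi|$ and $\mathcal G=\log\rho$. Then $|\nabla\mathcal G|$ is comparable to $\rho^{-1}$. The function
$$
\frac{V\cdot\nabla\mathcal G}{|\nabla\mathcal G|^2}=\Re\frac{(V_1-iV_2)\Phi}{\Phi'}
$$
is bounded and harmonic, and it is negative on $\partial\Omega$. Hence it is at most $-3c_2$ in $\Omega$ for some $c_2>0$. We decrease $c_0$ so that $c_0d\le c_2\mathcal G$ in $\{d\le d_0\}$. In this appendix we put
$$
\gamma=c_2\inf\rho^2|\nabla\mathcal G|^2,\qquad\theta(t)=\frac{|\Gamma_0|}\ep+\frac1{1+\gamma t}\le C .
$$
Assume that on $[0,t_\sharp]$, with a constant $A\ge\ep$,
\begin{equation}\label{boot2}
|v|\le c_2|\nabla\mathcal G|\quad\mbox{in}\ \Omega,\qquad\nu|\omega|\le A\theta\quad\mbox{on}\ \partial\Omega .
\end{equation}
The quantity $\|\rho v\|_\infty$ is continuous in time, because $v=\Gamma_0U+O(|x|^{-2})$ uniformly on bounded time intervals.

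By \eqref{boot2}, $u\cdot\nabla\mathcal G\le-2c_2|\nabla\mathcal G|^2$. For $\nu\le c_2/4$, the functions $F=(\rho^2+\gamma t)^{-2}$ and $B=\nu^{-1}\rho^{-c_2/\nu}$ therefore satisfy
\begin{align*}
\cL F&\ge(\rho^2+\gamma t)^{-3}\big(-2\gamma+(8c_2-16\nu)\rho^2|\nabla\mathcal G|^2\big)\ge\gamma(\rho^2+\gamma t)^{-3},\\
\cL B&\ge c_2^2\nu^{-1}|\nabla\mathcal G|^2B\ge4\gamma\rho^{-2}B .
\end{align*}
So $\cL(\theta B)\ge0$ where $\rho^2\le4(1+\gamma t)$. Elsewhere, for small $\nu$, we have $\cL(\theta B)\ge-\gamma B\ge-\nu\gamma(\rho^2+\gamma t)^{-3}$. Thus $\theta B+\nu F$ is a supersolution. Since $B\le E+\nu\rho^{-4}$, comparison gives
\begin{equation}\label{rest}
|\omega|\le A\theta E+r,\qquad r=\nu A\theta\rho^{-4}+C(\ep+\nu A)F .
\end{equation}
Here $r\le CA\rho^{-4}$ and $\|r\|_1+\|r\|_\infty\le C(\ep+\nu A)\theta$. By Lemma \ref{lem.BS},
$$
|v|\le CA\min\{\rho^{-1},\theta\}.
$$
By \eqref{orth}, $S=P_\infty\Gamma_0-\int_{\{d>\sqrt\nu\}}\omega P$. Hence $b|S|\le M(\ep+\nu A)\theta$ with a constant $M\ge1$ depending only on $\Omega$ and $V$.

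Take $A=8M\ep$. For small $\nu_0$ and $\ep_0$, Proposition \ref{prop.wall} with $a=CA\theta(t_0)$ gives, on the wall,
$$
\nu|\omega|\le M(\ep+\nu A)\theta+\tfrac14A\theta\le\tfrac12A\theta .
$$
Both inequalities in \eqref{boot2} are thereby improved, so they hold for all time. The bound $|v|\le CA\theta$ is the estimate of the theorem, and it gives convergence when $\Gamma_0=0$.

Finally, let $B_R$ contain the obstacle and the support of $E$. By \eqref{rest}, the circulation of $v$ along $|x|=R$ differs from $\Gamma_0$ by at most $C\nu|\Gamma_0|+C\ep(1+t)^{-1}$. If $\Gamma_0\neq0$ and $\nu$ is small, it does not tend to zero. \qed

\end{document}
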